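\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Dom}{\mathscr{D}}

\title{\textbf{Linear Instability of Thin Black Rings and of\\ Ultraspinning Myers-Perry Black Holes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the linearized Einstein equations have exponentially growing modes on all sufficiently thin Emparan-Reall black rings, and exponentially growing solutions on all sufficiently rapidly rotating singly spinning Myers-Perry black holes of dimension $D\geq6$. The growth cannot be removed by a change of gauge.
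\end{abstract}

\section{Introduction}

In four dimensions, vacuum black holes are stable. The Kerr metric has no growing modes \cite{Wh89}, and its nonlinear stability has recently been obtained in the whole subextremal range \cite{Hi26,Sz26}. A different picture is expected in higher dimensions. Gregory and Laflamme \cite{GL93} found numerically that black strings and black branes have growing modes, and Collingbourne \cite{Co21} proved this for the five dimensional string. Strings and branes are not asymptotically flat, but two families of asymptotically flat black holes resemble them in a limit. A thin black ring is locally close to a boosted string, and a rapidly rotating Myers-Perry black hole \cite{MP86} is close to a brane near its axis. This led Emparan-Reall \cite{ER02} and Emparan-Myers \cite{EM03} to predict that these black holes are unstable. Both predictions are supported by heuristic arguments and by numerical computations, see \cite{HM06,EEV06,SW15,FKT16} for rings and \cite{DFMSE09,DFMS10,FMR11} for Myers-Perry black holes. To our knowledge, neither has been proved.

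Several difficulties have to be overcome. The equations are not known to separate in the relevant sectors. The limits are singular, since the limiting spacetime describes only a small part of the black hole. For the ring there are two more. The unstable perturbations depend on the angle of rotation, so that the problem is superradiant and no variational principle is available. Moreover, the Gregory-Laflamme mode grows exponentially \emph{in space} along the boosted string, so that it cannot be bent into a periodic perturbation of the ring.

In this paper we prove both predictions at the linear level. A sufficiently thin ring has growing modes, smooth across the future horizon, for a number of azimuthal frequencies at least proportional to the ratio of its radius to its thickness (Theorem \ref{thm:ring}). A sufficiently rapidly rotating Myers-Perry black hole has perturbations with compactly supported data which grow exponentially on a fixed compact set, in every gauge (Theorem \ref{thm:MP}).

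Our starting point is the method of Besset \cite{Be20} for the charged Klein-Gordon equation on the De Sitter-Reissner-Nordstr\"om metric. He regards the superradiant quadratic pencil as a small deformation of a pencil which is understood, compares it with model operators at the ends, and locates its resonances by analytic Fredholm theory in two variables and a compactness argument. There the method excludes growing modes. We use it to transport one. The momentum along the ring takes the place of the charge, and the second complex variable is what allows us to pass from the static string to the boosted one. The principle behind this step, that for a causal equation instability does not depend on the Lorentz frame, is known in relativistic hydrodynamics \cite{Ga22}. Our estimate at the horizon is a version of those of Vasy \cite{Va13} and Warnick \cite{Wa15}, and uniform estimates in a singular limit of black hole metrics were used by Hintz \cite{Hi21} to prove mode stability.

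For Myers-Perry black holes the limit is not uniform along the horizon, and we deform a quadratic form instead of a resolvent. This form is the canonical energy of Hollands-Wald \cite{HW13}. We rely on a positivity theorem of Prabhu-Wald \cite{PW15}, who also showed that negative energy of a time derivative forces exponential growth. What was missing is a perturbation satisfying this criterion, and we construct one. The closest earlier result is due to Hollands-Ishibashi \cite{HI15}, who obtained data of negative energy on certain extremal black holes by transplanting them from the near horizon geometry. For rings, the closest rigorous results are \cite{Co21} and the logarithmic lower bound of Benomio \cite{Ben21} for the decay of scalar waves.

\paragraph{Organization of the paper.} Section \ref{sec:frame} introduces the two metrics, the quadratic pencil and the canonical energy. In Section \ref{sec:res} we define resonances and show that the boosted string has one with real momentum. The main theorems are stated in Section \ref{sec:main}. Section \ref{sec:est} contains estimates for the pencil which are uniform in the thickness of the ring. The theorems are proved in Sections \ref{sec:proofring} and \ref{sec:proofMP}. Two computations are deferred to the appendices.

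\paragraph{Notations.} Metrics have signature $(-,+,\dots,+)$, $\Box=\nabla^\alpha\nabla_\alpha$, and $\Lie$ is the Lie derivative. Products of $1$-forms or of vector fields are symmetric products. We write $\C^+=\{\Im\omega>0\}$, and $\dd\Omega_n$ is the round metric of $\mathbb{S}^n$. Sobolev exponents are integers, and functions on a manifold with boundary are not required to vanish at the boundary.

\section{Functional framework}\label{sec:frame}

\subsection{The linearized Einstein equations}

Let $g$ be Ricci flat. For a symmetric $2$-tensor $h$ and a $1$-form $\xi$, set
\[
\bar h:=h-\tfrac12(\tr h)g,\qquad(\delta^*\xi)_{\alpha\beta}:=\nabla_{(\alpha}\xi_{\beta)},\qquad(\Box_Lh)_{\alpha\beta}:=\Box h_{\alpha\beta}+2R_{\alpha\gamma\beta\delta}h^{\gamma\delta}.
\]
We will use the classical identities
\begin{equation}\label{eq:ident}
D_g\mathrm{Ric}(h)=-\tfrac12\Box_Lh+\delta^*\dv\bar h,\qquad\dv\overline{\Box_Lh}=\Box\dv\bar h,\qquad2\dv\overline{\delta^*\xi}=\Box\xi .
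\end{equation}
The linearized Einstein equations are $D_g\mathrm{Ric}(h)=0$. The solutions $\delta^*\xi$ are called \emph{pure gauge}.

\subsection{The black ring metric}

For $0<\nu<1$, let
\[
\varkappa:=\sqrt{1+\nu^2},\quad\ell:=\frac2{\varkappa^2},\quad c:=\sqrt{\ell(\ell-1)}\,\frac{1+\nu}{1-\nu},\quad F(\zeta):=1+\nu\ell\zeta,\quad G(\zeta):=(1-\zeta^2)(1+\nu\zeta).
\]
Up to a homothety, the black rings without conical singularity are the Ricci flat metrics \cite{ER02,ER06}
\begin{equation}\label{eq:ring}
g_\nu=-\frac{F(y)}{F(x)}\Big(\dd t-\frac{c(1+y)}{\varkappa F(y)}\dd\psi\Big)^2+\frac{F(x)}{\nu^2(x-y)^2}\Big(-\frac{G(y)}{\varkappa^2F(y)}\dd\psi^2-\frac{\dd y^2}{G(y)}+\mathsf{s}_\nu\Big).
\end{equation}
Here $-1\leq x\leq1$, $-1/\nu<y\leq-1$, the angles $\psi,\phi$ have period $2\pi$, and
\begin{equation}\label{eq:sphere}
\mathsf{s}_\nu:=\frac{\dd x^2}{G(x)}+\frac{G(x)\,\dd\phi^2}{\varkappa^2F(x)}=\frac1{1+\nu x}\Big(\dd\Omega_2-\frac{\nu^2\big((1-x^2)\dd\phi\big)^2}{1+\nu^2+2\nu x}\Big).
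\end{equation}
The last expression shows that $\mathsf{s}_\nu$ is a smooth metric on $\mathbb{S}^2$, depending smoothly on $\nu\in[0,1[$. The horizon is $y=-1/\nu$ and spatial infinity is the point $x=y=-1$. For small $\nu$, the ring has thickness about $1$ and radius about $1/\nu$.

\subsection{The thin limit}

Put $r:=-1/(\nu y)\in\left]1,1/\nu\right]$, $z:=\psi/(\nu\varkappa)$ and
\[
\mu:=r(r-1)(1-\nu^2r^2),\qquad\varpi:=\frac{(1+\nu xr)^2}{r^2F(x)}.
\]
Then
\begin{equation}\label{eq:inv}
g_\nu^{-1}=-\frac{rF(x)}{r-\ell}\partial_t^2+\varpi\Big(\frac{r^3(r-\ell)}{\mu}\Big(\partial_z-\frac{c(1-\nu r)}{r-\ell}\partial_t\Big)^2+\mu\partial_r^2+\mathsf{s}_\nu^{-1}\Big).
\end{equation}
This makes sense at $\nu=0$, where it is the dual of the boosted black string metric
\[
g_0=-\Big(1-\frac1r\Big)\dd\hat t^{\,2}+\Big(1-\frac1r\Big)^{-1}\dd r^2+r^2\dd\Omega_2+\dd\hat z^2,\qquad\hat t:=\sqrt2\,t-z,\quad\hat z:=\sqrt2\,z-t .
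\]
The two poles of \eqref{eq:inv} at $r=\ell$ cancel, because $\mu(\ell)=c^2(1-\nu\ell)^2$ and $\varpi=F(x)/\ell^2$ there. The polar part of the bracket at $r=1$ is that of $-K^2/\mu$, where
\[
K=K^t\partial_t+K^z\partial_z:=\sqrt\ell\,(1+\nu)\,\partial_t+\sqrt{\ell-1}\,\partial_z .
\]
For $\nu=0$, $K=\partial_{\hat t}$. Fix a smooth function $0\leq\chi(r)\leq1$, equal to $1$ for $r\leq2$ and to $0$ for $r\geq3$. Let $H'=r\chi/\mu$ with $H=0$ for $r\geq3$, and set $t_*:=t+K^tH$, $z_*:=z+K^zH$. In these coordinates,
\begin{equation}\label{eq:ingoing}
g_\nu^{-1}=\varpi\big(\mu\partial_r^2+2r\chi K\partial_r+\mathsf{s}_\nu^{-1}\big)+q(\partial_{t_*},\partial_{z_*}),
\end{equation}
where the quadratic form $q$ has coefficients smooth in $(\nu,r,x)$, up to $\nu=0$ and across $r=1$. The hypersurface $r=1$ is the future horizon. We denote by $\mathcal{M}_\nu=\R_{t_*}\times X_\nu$ the exterior of the ring together with this horizon. For the string we write $\mathcal{M}_0=\R_{t_*}\times\R_{z_*}\times X_0$ with $X_0:=\{r\geq1\}\subset\R^3$.

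For $\nu=0$, the function $\hat t_*:=\hat t+H$ satisfies $g_0^{-1}(\dd\hat t_*,\dd\hat t_*)=-\frac{r^2-\chi^2}{r(r-1)}<-1$, and $t_*\pm z_*=(\sqrt2\pm1)(\hat t_*\pm\hat z)$. Therefore
\begin{equation}\label{eq:cone}
\dd t_*+\dd z_*\ \text{ and }\ \dd t_*-\dd z_*\ \text{ are timelike on $\mathcal{M}_0$, with the same time orientation.}
\end{equation}
Far from the horizon the ring is almost flat. The following lemma is proved in Appendix \ref{app:far}.

\begin{lemma}\label{lem:far}
Let $0<\nu<1/8$. The region $\{r\geq4\}$ of $X_\nu$ can be identified with the complement of a solid torus in $\R^4$, in such a way that the Cartesian components of $g_\nu$ satisfy $|\partial^\alpha(g_\nu-\eta)|\leq C_\alpha r^{-1-|\alpha|}$. Here $\eta$ is the Minkowski metric and $C_\alpha$ does not depend on $\nu$.
\end{lemma}

By Lemma \ref{lem:far} for large $r$, and by continuity from $\nu=0$ for bounded $r$, $\dd t_*$ is uniformly timelike on $\mathcal{M}_\nu$ for $\nu$ small. We only consider such $\nu$.

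\subsection{The quadratic pencil}

Let $\mathcal{P}$ be either $-\Box_L$ on symmetric $2$-tensors or $-\Box$ on $1$-forms. We consider complex tensors $u$ on $\mathcal{M}_\nu$ such that
\[
\Lie_{\partial_t}u=0,\qquad\Lie_{\partial_z}u=\ii ku .
\]
For $\nu>0$ this requires $k=m\nu\varkappa$, where $m\in\mathbb{Z}$ is the azimuthal number. For $\nu=0$ we allow any $k\in\C$. The quadratic pencil is
\[
p_\nu(\omega,k)u:=\ee^{\ii\omega t_*}\mathcal{P}\big(\ee^{-\ii\omega t_*}u\big).
\]
In $\{r<1/\nu\}$ we identify $u$ with the components of $\ee^{-\ii kz_*}u$ in the frame formed by $\dd t_*$, $\dd z_*$ and the Cartesian frame of $\R^3$. These are functions on $X_0$. On each set $\{r\leq R\}$, $p_\nu(\omega,k)$ is then a differential operator in three variables, polynomial in $(\omega,k)$ and smooth in $\nu$ up to $\nu=0$.

For real $k$, let $H^s$ be the Sobolev space of such tensors, defined by means of the Riemannian metric $g_\nu+2\mathsf{n}^2$, where $\mathsf{n}$ is the unit conormal to the level sets of $t_*$. In the norm $\|\cdot\|_s$ we average over $z_*$ instead of integrating. For bounded $k$ and small $\nu$, this norm has the following properties.
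\begin{itemize}
\item On each set $\{r\leq R\}$, it is uniformly equivalent to the Sobolev norm of the components on $X_0$, and it depends continuously on $(\nu,k)$.
\item For large $r$ and $\nu>0$, it is uniformly equivalent to the Euclidean Sobolev norm on $\R^4$, divided by the square root of the period of $z$.
\end{itemize}
For $\nu=0$, $H^s$ is the usual space $H^s(X_0)$, and we use this space for complex $k$ too. We set $H^\infty:=\bigcap_sH^s$.

We realize the pencil on the completion $\Dom^s$ of the smooth compactly supported tensors for the norm $\|u\|_s+\|p_\nu(\omega,k)u\|_{s-1}$. Changing $\omega$ (or $k$, if $\nu=0$) modifies the pencil by a first order operator, and so does not change $\Dom^s$. We have $H^{s+1}\subset\Dom^s\subset H^s$.

\subsection{The Myers-Perry metric and the canonical energy}\label{sec:MPframe}

Let $D\geq6$ and $n:=D-4$. The singly spinning Myers-Perry metric with horizon radius $1$ and rotation parameter $a>0$ is
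\[
g=-\dd t^2+\frac{1+a^2}{r^{n-1}\Sigma}\big(\dd t-a\sin^2\theta\,\dd\phi\big)^2+\frac\Sigma\Delta\dd r^2+\Sigma\,\dd\theta^2+(r^2+a^2)\sin^2\theta\,\dd\phi^2+r^2\cos^2\theta\,\dd\Omega_n,
\]
with $\Sigma:=r^2+a^2\cos^2\theta$ and $\Delta:=r^2+a^2-(1+a^2)r^{1-n}$. The horizon is nondegenerate. The exterior $\{r>1\}$ is globally hyperbolic with Cauchy hypersurface $S:=\{t=0\}$, and $\iota:(t,\phi)\mapsto(-t,-\phi)$ is an isometry. Put $\varepsilon:=1/a$ and $b:=a\sin\theta$. On compact subsets of $\{r>1,\,b>0\}$, $g$ is smooth in $\varepsilon$ up to $\varepsilon=0$, where it is the black brane metric \cite{EM03}
\begin{equation}\label{eq:brane}
-f\,\dd t^2+f^{-1}\dd r^2+r^2\dd\Omega_n+\dd b^2+b^2\dd\phi^2,\qquad f:=1-r^{1-n}.
\end{equation}

We recall some standard facts, see \cite{FH13,HW13}. Let $(\gamma,\pi)$ be the metric and the ADM momentum of $S$, and let $N,\beta$ be the lapse and the shift of $T:=\partial_t$. Every compactly supported solution $u=(\delta\gamma,\delta\pi)$ of the linearized constraints is the Cauchy data of a solution $h$ of the linearized Einstein equations with spatially compact support. The symplectic form
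\[
W(h,h'):=\int_S\big(\delta\pi\cdot\delta\gamma'-\delta\pi'\cdot\delta\gamma\big)
\]
is invariant under time translations, and vanishes when $h'=\delta^*\xi$ for an arbitrary smooth $\xi$. The \emph{canonical energy} $E(h,h'):=W(h,\Lie_Th')$ is a symmetric form on spatially compact solutions. It equals $\mathfrak{H}''(u,u')$, where $\mathfrak{H}''$ is the Hessian at $(\gamma,\pi)$ of the Hamiltonian
\[
\mathfrak{H}=\int_S\frac{N}{\sqrt\gamma}\Big(|\pi|^2-\frac{(\tr\pi)^2}{D-2}\Big)-N\sqrt\gamma\,\mathrm{Scal}_\gamma-2\beta\cdot\dv\pi,
\]
with $N$ and $\beta$ held fixed. Let $\mathbf{A}$ be the linearization of the Hamiltonian vector field of $\mathfrak{H}$. It is a differential operator, and $\Lie_Th$ has Cauchy data $\mathbf{A}u$ up to pure gauge data. Hence
\begin{equation}\label{eq:energies}
E(h,h)=\mathfrak{H}''(u,u),\qquad E(\Lie_Th,\Lie_Th)=\mathfrak{H}''(\mathbf{A}u,\mathbf{A}u).
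\end{equation}
We will need the following case of the positivity of the kinetic energy. The boundary conditions of \cite{PW15} at the horizon and at infinity hold trivially for compactly supported data.

\begin{theorem}[Prabhu-Wald \cite{PW15}]\label{thm:PW}
If $h$ is a real spatially compact solution on the exterior such that $\Lie_{\partial_\phi}h=0$ and $\iota^*h=-h$, then $E(h,h)\geq0$.
\end{theorem}

\section{Meromorphic inverse and resonances}\label{sec:res}

Our strategy for the ring is the following.
\begin{enumerate}
\item[$(i)$] The pencils of the ring and of the string are Fredholm of index $0$. For the string this holds in the tube
\[
\mathcal{T}:=\big\{(\omega,k)\in\C^2\ \big\vert\ \Im\omega>|\Im k|\big\}.
\]
\item[$(ii)$] The Gregory-Laflamme mode gives a point of $\mathcal{T}$ with $\Im k>0$ where $p_0$ is not invertible. A maximum principle on the set of such points produces one with $k$ real.
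\item[$(iii)$] This resonance persists for small $\nu>0$.
\item[$(iv)$] The pencil on $1$-forms has no resonance nearby. The mode therefore solves the linearized Einstein equations and is not pure gauge.
\end{enumerate}
This section deals with $(i)$ and $(ii)$. It uses the a priori estimate of Theorem \ref{thm:est} below, whose proof is independent of it. The integer $s_0\geq4$ is the one given by that theorem.

\subsection{The Fredholm property}

We call \emph{half-strip} a set $\mathcal{O}=\{|\Re\omega|<A,\ \Im\omega>\sigma\}$ with $A,\sigma>0$.

\begin{proposition}\label{prop:Fred}
Let $\mathcal{O}$ be a half-strip. There exists $\nu_1>0$ such that the following holds for all $s\geq s_0$.
\begin{enumerate}
\item The operators $p_\nu(\omega,k):\Dom^s\to H^{s-1}$ form a holomorphic family of Fredholm operators of index $0$, for $(\omega,k)\in\mathcal{T}$ if $\nu=0$, and for $\omega\in\mathcal{O}$ if $0<\nu<\nu_1$.
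\item For real $k$, the inverse is meromorphic in $\omega$. Its poles do not depend on $s$, and at each pole the kernel of $p_\nu(\omega,k)$ contains a nonzero element of $H^\infty$.
\end{enumerate}
\end{proposition}

We call these poles \emph{resonances}.

\begin{proof}
By Theorem \ref{thm:est} and Rellich's theorem, the pencil has finite dimensional kernel and closed range. The index of such operators is locally constant \cite[Thm. IV.5.17]{Ka}, and $\mathcal{T}$ and $\mathcal{O}$ are connected. It is thus enough to show that the pencil is bijective when $k$ is real and $\Im\omega$ is large. If $\nu=0$, we then regard $z$ as periodic.

Formula \eqref{eq:ingoing} extends the metric to $r\geq1-\delta$, and $r=1-\delta$ is a spacelike boundary through which causal curves leave. The coefficients of $\mathcal{P}$ are bounded with all their derivatives. By the standard energy estimates, the forward Cauchy problem is well posed in $H^s\times H^{s-1}$, with a bound $C\ee^{M_st_*}$. If $\Im\omega>M_s$, the pencil is therefore injective on $H^s$. If $\Im\omega>M_{s+1}$ and $v\in H^s$, Duhamel's integral from $t_*=-\infty$ with source $\ee^{-\ii\omega t_*}v$ converges and gives $u\in H^{s+1}\subset\Dom^s$ with $p_\nu u=v$. The range is dense and closed, so the pencil is onto. This proves Part 1, and analytic Fredholm theory gives the meromorphy.

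If $s'>s$, the inverses at the levels $s$ and $s'$ agree on $H^{s'-1}$ wherever both exist. At a pole, the leading Laurent coefficient does not vanish on some smooth compactly supported $v$, by density. The Laurent expansion of $p_\nu^{-1}v$ is the same at all levels. Hence the pole is present at all levels, and the leading coefficient of this expansion is a nonzero element of $H^\infty$ in the kernel.
\end{proof}

\subsection{Study of the black string}

\begin{lemma}\label{lem:string}
Let $(\omega,k)\in\mathcal{T}$.
\begin{enumerate}
\item On $1$-forms, $p_0(\omega,k)$ is injective on $H^{s_0}$.
\item There exists $M>0$ such that, on $2$-tensors, $p_0(\omega,k)$ is injective on $H^{s_0}$ if $\Im\omega-|\Im k|>M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be a future directed causal vector field on $\mathcal{M}_0$, equal to $\ee^{2(t_*\Im\omega-z_*\Im k)}$ times a field which is independent of $(t_*,z_*)$ and integrable on $X_0$ together with its first derivatives. We have $J(r)\leq0$ at the horizon, and $|J(z_*)|\leq J(t_*)$ by \eqref{eq:cone}. Integrating over $X_0$ with the volume density of $g_0$, we obtain
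\begin{equation}\label{eq:flux}
\int_{X_0}\dv J=2\int_{X_0}\big(\Im\omega\,J(t_*)-\Im k\,J(z_*)\big)-\int_{r=1}J(r)\ \geq\ 2\big(\Im\omega-|\Im k|\big)\int_{X_0}J(t_*).
\end{equation}

Let $\xi$ be a mode solution of $\Box\xi=0$ with profile in $H^{s_0}$. The Killing field $K=\partial_{\hat t}$ is causal, and timelike for $r>1$. The $K$-energy current of a complex scalar or Maxwell field is thus causal and divergence free, and \eqref{eq:flux} shows that scalar and Maxwell modes vanish. Since $\Box\dv\xi=0$, we get $\dv\xi=0$. Then $\dd\xi$ is a Maxwell field, so $\dd\xi=0$. By Cartan's formula,
\[
-\ii(\sqrt2\,\omega-k)\,\xi=\Lie_K\xi=\dd\big(\xi(K)\big),
\]
and $\sqrt2\,\omega-k\neq0$. Hence $\xi(K)$ is a scalar mode, so it vanishes, and $\xi=0$.

Now let $U$ be a mode solution of $\Box_LU=0$. Its components satisfy scalar wave equations with right-hand sides $O(|U|+|\partial U|)$. Let $J$ be the sum of their energy currents for the future unit normal to the level sets of $t_*$. Then $J(t_*)\geq C^{-1}|\partial U|^2$ and $|\dv J|\leq C(|\partial U|^2+|U|^2)$, with $C$ independent of $(\omega,k)$. As $|U|\leq|\partial U|$ when $|\omega|\geq1$, Part 2 follows from \eqref{eq:flux}.
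\end{proof}

\begin{theorem}[Collingbourne \cite{Co21}]\label{thm:Co}
There exist a real $\hat k\neq0$, $\hat\sigma>0$ and a nonzero solution $h=\ee^{\hat\sigma\hat t+\ii\hat k\hat z}h_0$ of the linearized Einstein equations on the string, with $h_0$ independent of $(\hat t,\hat z)$, which satisfies $\dv h=0$ and $\tr h=0$, extends smoothly to the future horizon and decays exponentially as $r\to\infty$.
\end{theorem}

By \eqref{eq:ident}, this solution satisfies $\Box_Lh=0$. By ellipticity for large $r$, its derivatives decay exponentially too. In the boosted frame its frequencies are
\[
\omega_{\mathrm{GL}}=\hat k+\ii\sqrt2\,\hat\sigma,\qquad k_{\mathrm{GL}}=\sqrt2\,\hat k+\ii\hat\sigma .
\]
This is a point of $\mathcal{T}$, but $k_{\mathrm{GL}}$ is not real.

\begin{proposition}\label{prop:real}
There exists $k_0\in\R$ such that $p_0(\cdot,k_0)$, acting on $2$-tensors, has a resonance $\omega_0\in\C^+$.
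\end{proposition}

\begin{proof}
Let $\mathcal{Z}$ be the set of points of $\mathcal{T}$ where $p_0:\Dom^{s_0}\to H^{s_0-1}$ is not invertible. It is closed in $\mathcal{T}$ and contains $(\omega_{\mathrm{GL}},k_{\mathrm{GL}})$. Since the index is $0$, $\mathcal{Z}$ is locally the zero set of a holomorphic function of two variables, the determinant of a finite dimensional reduction. In particular every point of $\mathcal{Z}$ is the centre of a nonconstant holomorphic disc contained in $\mathcal{Z}$. On $\mathcal{Z}_+:=\mathcal{Z}\cap\{\Im k\geq0\}$, consider
\[
\Phi(\omega,k):=\Im\omega-\Im k-\epsilon\ln\big|(\omega+\ii)(k+\ii)\big| .
\]
As $\Im\omega_{\mathrm{GL}}-\Im k_{\mathrm{GL}}=(\sqrt2-1)\hat\sigma$, we can fix $\epsilon>0$ such that $\Phi_0:=\Phi(\omega_{\mathrm{GL}},k_{\mathrm{GL}})>0$.

The set $\mathcal{Z}_+\cap\{\Phi\geq\Phi_0\}$ is compact. Indeed, $|\omega+\ii|$ and $|k+\ii|$ are at least $1$. The set is therefore bounded, because $\Im\omega-\Im k\leq M$ by Lemma \ref{lem:string}, and it is closed in $\C^2$, because $\Im\omega-\Im k\geq\Phi_0$ on it. So $\Phi$ attains its maximum over $\mathcal{Z}_+$ on a nonempty compact set $\mathcal{S}$.

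Assume that $\Im k>0$ on $\mathcal{S}$. Choose a point of $\mathcal{S}$ where $|\omega|^2+|k|^2$ is maximal, and a small nonconstant holomorphic disc in $\mathcal{Z}_+$ centred there. Along the disc $\Phi$ is harmonic and has an interior maximum, so the disc lies in $\mathcal{S}$. Then $|\omega|^2+|k|^2$ has an interior maximum along the disc, which is impossible. Hence $\mathcal{S}$ contains a point $(\omega_0,k_0)$ with $k_0$ real, and $\Im\omega_0\geq\Phi_0$.
\end{proof}

\section{Instability of black rings and of Myers-Perry black holes}\label{sec:main}

We can now state our results. They are proved in Sections \ref{sec:proofring} and \ref{sec:proofMP}.

\begin{theorem}[Thin black rings]\label{thm:ring}
There exist $\nu_0,\sigma_0>0$ and a nonempty open interval $I\subset\R\setminus\{0\}$ with the following property. Let $0<\nu<\nu_0$ and let $m$ be an integer such that $m\nu\sqrt{1+\nu^2}\in I$. Then there exist $\omega\in\C$ with $\Im\omega\geq\sigma_0$ and $u\in H^\infty$ with azimuthal number $m$ such that $h:=\ee^{-\ii\omega t_*}u$ satisfies:
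\begin{itemize}
\item[(i)] $h$ is smooth on $\mathcal{M}_\nu$, future horizon included, and $D_{g_\nu}\mathrm{Ric}(h)=0$, $\dv\bar h=0$;
\item[(ii)] there is no smooth $1$-form $\xi$ on $\mathcal{M}_\nu$ such that $h=\delta^*\xi$.
\end{itemize}
\end{theorem}

\begin{theorem}[Ultraspinning black holes]\label{thm:MP}
Let $D\geq6$. There exist $a_0,\sigma_1>0$ with the following property. On the exterior of the Myers-Perry black hole with $a\geq a_0$, there is a smooth real solution $h$ of the linearized Einstein equations, with $\Lie_{\partial_\phi}h=0$ and compactly supported Cauchy data, and there are a compact set $\mathcal{K}\subset S$ and $c_1>0$, such that
\[
\sup_{\{t\}\times\mathcal{K}}\big(|h+\delta^*\xi|+|\nabla(h+\delta^*\xi)|\big)\geq c_1\cosh(\sigma_1t)
\]
for all $t\in\R$ and all smooth $1$-forms $\xi$. The norms are taken with a fixed stationary Riemannian metric.
\end{theorem}

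\begin{remark}
\begin{enumerate}
\item For small $\nu$, the number of admissible integers $m$ in Theorem \ref{thm:ring} is at least proportional to $1/\nu$. The proof shows more: every resonance of the string in $\C^+$ with real momentum is a limit of frequencies of such modes.
\item In both theorems the growth rate is bounded from below in units of the thickness of the horizon, as expected for a Gregory-Laflamme instability.
\item No condition is imposed on $\xi$ at infinity or in time, in either theorem.
\item The thresholds $\nu_0$ and $a_0$ are not explicit. We do not treat rings which are not thin, nor the nonlinear equations. In Theorem \ref{thm:MP} we obtain exponential growth but do not claim that $h$ is a single mode.
\end{enumerate}
\end{remark}

\section{Estimates for the quadratic pencil}\label{sec:est}

We divide space into three overlapping zones, depending on a large number $L$:
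\begin{itemize}
\item zone I is $\{1\leq r\leq2\}$,
\item zone II is $\{3/2\leq r\leq L+1\}$,
\item zone III is $\{r\geq L\}$.
\end{itemize}
The aim of this section is the estimate
\begin{equation}\label{eq:apriori}
\|u\|_s\leq C\big(\|p_\nu(\omega,k)u\|_{s-1}+\|u\|_{H^{s-1}(r\leq L+2)}\big),\qquad u\in\Dom^s,
\end{equation}
both for $2$-tensors and for $1$-forms.

\begin{theorem}\label{thm:est}
There exists an integer $s_0\geq4$ such that the following holds.
\begin{enumerate}
\item For each half-strip $\mathcal{O}$ there exist $L$ and $\nu_1>0$ such that \eqref{eq:apriori} holds for all $s\geq s_0$, $0<\nu<\nu_1$ and $\omega\in\mathcal{O}$. For fixed $s$, the constant $C$ is uniform in $\nu$ and in bounded $(\omega,k)$.
\item For $\nu=0$ and $s\geq s_0$, \eqref{eq:apriori} holds uniformly on each compact subset of $\mathcal{T}$, with $L$ depending on this subset.
\end{enumerate}
\end{theorem}

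By the definition of $\Dom^s$, we may assume that $u$ is smooth and compactly supported. We write $p$ for $p_\nu(\omega,k)$.

\subsection{Estimates in the zone I}

Let $v$ be smooth and supported in $\{1\leq r<2\}$. We show that
\begin{equation}\label{eq:zoneI}
\|v\|_s\lesssim\|pv\|_{s-1}+\|v\|_{s-1}.
\end{equation}
Let $\Delta_\nu\geq0$ be the Laplacian of $\mathsf{s}_\nu$ and $\nabla_{\!\mathsf{s}}$ its gradient, acting on each component. They commute with $\partial_r$. By \eqref{eq:ingoing},
\begin{equation}\label{eq:normal}
\varpi^{-1}p=-\mu\partial_r^2+\Delta_\nu+(2\ii r\tilde\omega+B)\partial_r+Z_1+Z_0,\qquad\tilde\omega:=K^t\omega-K^zk .
\end{equation}
Here $B$ and $Z_0$ are matrix valued functions, and $Z_1$ is a first order operator on $\mathbb{S}^2$ with matrix coefficients depending on $r$. Neither $B$ nor $Z_1$ depends on $(\omega,k)$. In both parts of the theorem we have $\Im\tilde\omega>0$.

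Put $w:=\partial_r^{s-1}v$ and write $'$ for $\partial_r$. Differentiating \eqref{eq:normal} $s-1$ times gives
\[
-\mu w''-(s-1)\mu'w'+\Delta_\nu w+(2\ii r\tilde\omega+B)w'+Z_1w=e,\qquad\|e\|_{L^2}\lesssim\|pv\|_{s-1}+\|v\|_{s-1}.
\]
We take the real part of the scalar product with $-rw'$, for the measure $\dd r\,\mathrm{dvol}_{\mathsf{s}_\nu}$. Since $\mu(1)=0$, the first three terms give
\[
\int\Big((s-1)r\mu'-\tfrac12(r\mu)'\Big)|w'|^2+\frac12\int|\nabla_{\!\mathsf{s}}w|^2+\frac12\int_{r=1}|\nabla_{\!\mathsf{s}}w|^2 .
\]
The term containing $\tilde\omega$ gives $2\Im\tilde\omega\int r^2|w'|^2\geq0$. The terms containing $B$ and $Z_1$ are bounded in absolute value by
\[
\frac14\int|\nabla_{\!\mathsf{s}}w|^2+C_0\int|w'|^2+C_0\int|w|^2,
\]
with $C_0$ independent of $s$, $\omega$, $k$ and of small $\nu$. As $\mu'\geq1/2$ on $[1,2]$ for small $\nu$, there is a fixed $s_0$ such that, for $s\geq s_0$,
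\[
\|\partial_r^sv\|_{L^2}+\|\nabla_{\!\mathsf{s}}\partial_r^{s-1}v\|_{L^2}\lesssim\|pv\|_{s-1}+\|v\|_{s-1}.
\]
For $2\leq j\leq s$, equation \eqref{eq:normal} and the ellipticity of $\Delta_\nu$ on $\mathbb{S}^2$ yield
\[
\|\nabla_{\!\mathsf{s}}^j\partial_r^{s-j}v\|_{L^2}\lesssim\|pv\|_{s-2}+\|\nabla_{\!\mathsf{s}}^{j-2}\partial_r^{s-j+2}v\|_{L^2}+\|v\|_{s-1}.
\]
An induction on $j$ proves \eqref{eq:zoneI}.

\subsection{Estimates in the zone II}

Assume that $\nu(L+2)<1/2$. As an operator on $X_0$, $p$ has the scalar principal symbol defined by $\varpi(\mu\partial_r^2+\mathsf{s}_\nu^{-1})$. It is uniformly elliptic for $5/4\leq r\leq L+2$. Note that this includes the ergosurface $r=\ell$: derivatives along the ring are of order zero because $k$ is fixed. By interior elliptic regularity,
\begin{equation}\label{eq:zoneII}
\|u\|_{H^s(3/2\leq r\leq L+1)}\lesssim\|pu\|_{s-2}+\|u\|_{H^{s-1}(r\leq L+2)}.
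\end{equation}

\subsection{Estimates in the zone III}

Let $v$ be supported in $\{r\geq L\}$. We show that, for $L$ large enough,
\begin{equation}\label{eq:zoneIII}
\|v\|_s\lesssim\|pv\|_{s-2}.
\end{equation}
Assume first that $\nu>0$. By Lemma \ref{lem:far}, in Cartesian components on $\R^4$,
\[
p=-\sum_{i=1}^4\partial_i^2-\omega^2+\sum_{|\alpha|+j\leq2}a_{\alpha j}\,\omega^j\partial^\alpha,\qquad|\partial^\beta a_{\alpha j}|\leq C_\beta r^{-1}.
\]
For $\omega\in\mathcal{O}$ and $\zeta\in\R^4$ we have $\big||\zeta|^2-\omega^2\big|\geq c_{\mathcal{O}}(1+|\zeta|^2+|\omega|^2)$. By Plancherel's theorem,
\[
\sum_{|\alpha|+j\leq2}|\omega|^j\|\partial^\alpha v\|_{L^2}\leq C\|pv\|_{L^2}+\frac CL\sum_{|\alpha|+j\leq2}|\omega|^j\|\partial^\alpha v\|_{L^2},
\]
where $C$ depends only on $\mathcal{O}$. We fix $L>2C$, so large that $p$ is uniformly elliptic on $\{r\geq L-1\}$, and then $\nu_1<1/(2L+4)$. This gives \eqref{eq:zoneIII} for $s=2$, and for all $s$ by elliptic regularity.

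For $\nu=0$ the argument is the same on $\R^3$, with the symbol $|\zeta|^2+k^2-\omega^2$. It does not vanish, because $\omega^2-k^2=(\omega-k)(\omega+k)$ is a product of two elements of $\C^+$ and hence is not in $[0,+\infty[$.

\begin{proof}[Proof of Theorem \ref{thm:est}]
We apply \eqref{eq:zoneI} to $\chi_1(r)u$ and \eqref{eq:zoneIII} to $\chi_3(r)u$, where $\chi_1=1$ for $r\leq3/2$ and $\chi_3=1$ for $r\geq L+1$. The commutators $[p,\chi_1]$ and $[p,\chi_3]$ are of first order and supported in the zone II, so they are controlled by \eqref{eq:zoneII}. The sum of the three estimates gives \eqref{eq:apriori}.
\end{proof}

\section{Proof of Theorem \ref{thm:ring}}\label{sec:proofring}

In this section $s:=s_0+1$. The following lemma applies to $2$-tensors and to $1$-forms.

\begin{lemma}\label{lem:unif}
Let $k_0\in\R$ and let $\mathcal{C}\subset\C^+$ be a compact set containing no resonance of $p_0(\cdot,k_0)$. There exist $C,\epsilon>0$ such that $p_\nu(\omega,k):\Dom^s\to H^{s-1}$ is invertible and
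\[
\|u\|_s\leq C\|p_\nu(\omega,k)u\|_{s-1},\qquad u\in\Dom^s,
\]
whenever $\omega\in\mathcal{C}$, $0<\nu<\epsilon$ and $k\in\nu\varkappa\mathbb{Z}$ satisfies $|k-k_0|<\epsilon$.
\end{lemma}

\begin{proof}
Since the index is $0$, it is enough to prove the estimate. If it fails, there are $\nu_j\to0$, $k_j\to k_0$, $\omega_j\to\omega\in\mathcal{C}$ and $u_j$ such that $\|u_j\|_s=1$ and $\|p_{\nu_j}(\omega_j,k_j)u_j\|_{s-1}\to0$. We view the $u_j$ as functions on larger and larger parts of $X_0$. A subsequence converges to some $u$, weakly in $H^s(r\leq R)$ and strongly in $H^{s-1}(r\leq R)$, for every $R$.

The norms and the coefficients converge on $\{r\leq R\}$. Hence $\|u\|_s\leq1$ and $p_0(\omega,k_0)u=0$. By \eqref{eq:apriori}, $\|u_j\|_{H^{s-1}(r\leq L+2)}$ is bounded from below, so $u\neq0$. As $H^s\subset\Dom^{s_0}$, $\omega$ is a resonance of the string, a contradiction.
\end{proof}

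Let $(\omega_0,k_0)$ be given by Proposition \ref{prop:real}. Let $\mathbb{D}$ be a closed disc centred at $\omega_0$, of radius less than $\sigma_0:=\frac12\Im\omega_0$, which contains no other resonance of $p_0(\cdot,k_0)$.

\paragraph{Existence of a resonance.} We claim that $p_\nu(\cdot,k)$, acting on $2$-tensors, has a resonance in $\mathbb{D}$ as soon as $\nu$ and $|k-k_0|$ are small. Otherwise there are $\nu_j\to0$ and $k_j\to k_0$ such that $p_{\nu_j}(\cdot,k_j)^{-1}:H^{s-1}\to H^s$ is holomorphic near $\mathbb{D}$. By Lemma \ref{lem:unif} with $\mathcal{C}=\partial\mathbb{D}$ and the maximum principle, its norm at $\omega_0$ is bounded by a constant $C$ for all large $j$.

Let $u_0\in H^\infty$ be a nonzero element of the kernel of $p_0(\omega_0,k_0)$ and let $u_R:=\chi(r/R)u_0$. For fixed $R$ and large $j$, the components of $u_R$ define a tensor on $\mathcal{M}_{\nu_j}$ with momentum $k_j$, and $\|u_R\|_s\leq C\|p_{\nu_j}(\omega_0,k_j)u_R\|_{s-1}$. Letting $j\to\infty$, we obtain on the string
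\[
\|u_R\|_s\leq C\big\|[p_0(\omega_0,k_0),\chi(r/R)]u_0\big\|_{s-1}.
\]
The right-hand side tends to $0$ as $R\to\infty$, which is absurd.

We can thus fix $\epsilon>0$ such that there is a resonance $\omega\in\mathbb{D}$ whenever $\nu<\epsilon$ and $|k-k_0|<\epsilon$. By Proposition \ref{prop:Fred}, there is then a nonzero $u\in H^\infty$ such that $h:=\ee^{-\ii\omega t_*}u$ solves $\Box_Lh=0$.

\paragraph{Proof of (i).} By Lemma \ref{lem:string}, we can apply Lemma \ref{lem:unif} to $1$-forms with $\mathcal{C}=\mathbb{D}$. After decreasing $\epsilon$, we get:
\begin{equation}\label{eq:noform}
\text{if $\xi\in\ee^{-\ii\omega t_*}H^\infty$ is a $1$-form with momentum $k$ and $\Box\xi=0$, then $\xi=0$.}
\end{equation}
By \eqref{eq:ident}, this applies to $\dv\bar h$. Hence $\dv\bar h=0$ and $D_{g_\nu}\mathrm{Ric}(h)=0$.

\paragraph{Proof of (ii).} Write $T:=\partial_t$. We first show that a smooth $1$-form $\xi$ with momentum $k$ vanishes if it satisfies
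\begin{equation}\label{eq:gaugemode}
\Lie_T\xi=-\ii\omega\xi,\qquad\delta^*\xi=h',\qquad h'\in\{0,h\}.
\end{equation}
Decompose $\nabla\xi=h'+\Psi$ with $\Psi$ antisymmetric. The Ricci and Bianchi identities give
\begin{equation}\label{eq:transport}
\nabla_\alpha\Psi_{\beta\gamma}=\nabla_\beta h'_{\alpha\gamma}-\nabla_\gamma h'_{\alpha\beta}+(\mathrm{Riem}*\xi)_{\alpha\beta\gamma},
\end{equation}
where $*$ denotes a contraction. We have $\Lie_T\Psi=-\ii\omega\Psi$ and $\Lie_T=\nabla_T+O(|\nabla T|)$. By Lemma \ref{lem:far}, the following pointwise bounds hold for large $r$:
\[
|\omega||\xi|\leq C\big(|h'|+|\Psi|+r^{-1}|\xi|\big),\qquad|\omega||\Psi|\leq C\big(|\nabla h'|+r^{-1}|\xi|+r^{-1}|\Psi|\big).
\]
As $|\omega|\geq\sigma_0$, there is $L'$ independent of $\nu$ such that $|\xi|+|\Psi|\lesssim|h'|+|\nabla h'|$ for $r\geq L'$. If $\nu<1/(2L')$, the set $\{r\leq L'\}$ is compact in $X_\nu$. So $\ee^{\ii\omega t_*}\xi\in H^1$, and differentiating \eqref{eq:transport} shows that it belongs to $H^\infty$. Since $\Box\xi=2\dv\bar h'=0$, \eqref{eq:noform} gives $\xi=0$.

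Assume now that $h=\delta^*\xi$ for some smooth $\xi$. Taking a Fourier component in $\psi$, we may assume that $\xi$ has momentum $k$. Then $(\Lie_T+\ii\omega)\xi$ belongs to the space $\mathfrak{k}$ of complex Killing forms with momentum $k$, which is finite dimensional and invariant under $\Lie_T$. By the case $h'=0$ of \eqref{eq:gaugemode}, $\Lie_T+\ii\omega$ is injective on $\mathfrak{k}$, hence bijective. After subtracting an element of $\mathfrak{k}$ from $\xi$, \eqref{eq:gaugemode} holds with $h'=h$. Then $\xi=0$ and $h=0$, a contradiction.

The theorem follows with $\nu_0:=\min\{\epsilon,1/(2L')\}$ and any nonempty open interval $I\subset\left]k_0-\epsilon,k_0+\epsilon\right[\setminus\{0\}$.\qed

\section{Proof of Theorem \ref{thm:MP}}\label{sec:proofMP}

We use the notations of Subsection \ref{sec:MPframe}. For $\varepsilon\geq0$, the metric of $S$ has the form
\[
\gamma=\gamma_2+R_1^2\,\dd\phi^2+R_2^2\,\dd\Omega_n,
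\]
where $\gamma_2$ is a metric and $R_1,R_2$ are functions in the variables $(r,b)$. We say that a tensor is \emph{polar} if it has the form $\Pi=\Pi_2+\pi_1R_1^2\dd\phi^2+\pi_2R_2^2\dd\Omega_n$, with $\Pi_2$ a symmetric tensor and $\pi_1,\pi_2$ functions in these variables. Its divergence is
\begin{equation}\label{eq:divpolar}
\dv\Pi=(R_1R_2^n)^{-1}\dv_{\gamma_2}(R_1R_2^n\Pi_2)-\pi_1\,\dd\ln R_1-n\pi_2\,\dd\ln R_2 .
\end{equation}
The next lemma is proved in Appendix \ref{app:brane}.

\begin{lemma}\label{lem:brane}
On the black brane \eqref{eq:brane}, there is a smooth divergence free polar tensor $\Pi$, compactly supported in $\{r>1,\,b>0\}$, such that $u=(0,\sqrt\gamma\,\Pi)$ satisfies $\mathfrak{H}''(\mathbf{A}u,\mathbf{A}u)<0$.
\end{lemma}

\paragraph{Deformation of the data.} At $\varepsilon=0$ we have $R_1=b$ and $R_2=r$. Hence $\dd R_1$ and $\dd R_2$ are linearly independent on the support of $\Pi$ for small $\varepsilon$. We keep $\Pi_2$ fixed and solve the equation $\dv\Pi_\varepsilon=0$ algebraically for $\pi_1$ and $\pi_2$, using \eqref{eq:divpolar}. The tensor $\Pi_\varepsilon$ is smooth in $\varepsilon$, equals $\Pi$ at $\varepsilon=0$, and is supported in a fixed compact set.

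The data $u_\varepsilon:=(0,\sqrt\gamma\,\Pi_\varepsilon)$ satisfy the linearized momentum constraint, which reads $\dv\Pi_\varepsilon=0$. They also satisfy the linearized Hamiltonian constraint. Indeed, the background momentum $\pi$ has only $r\phi$ and $b\phi$ components, so it is trace free and orthogonal to $\Pi_\varepsilon$.

Let $h$ be a spatially compact solution with data $u_\varepsilon$. These data are invariant under rotations in $\phi$ and change sign under $\iota$, which reverses the normal to $S$. Averaging over the rotations and taking the odd part, we may assume that $\Lie_{\partial_\phi}h=0$ and $\iota^*h=-h$. The two quantities in \eqref{eq:energies} are integrals, over a fixed compact set, of expressions which are continuous in $\varepsilon$. By Lemma \ref{lem:brane}, there are $c',C'>0$ such that for all small $\varepsilon>0$,
\begin{equation}\label{eq:negative}
E(h,h)\leq C',\qquad E(\Lie_Th,\Lie_Th)\leq-c' .
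\end{equation}

\paragraph{Exponential growth.} We give a short proof of the criterion of \cite{PW15}, in a form which yields growth on a compact set. Let $h_\tau$ be the pullback of $h$ by the time translation $t\mapsto t+\tau$, and let $\Gamma(\tau):=E(h,h_\tau)$. As $E$ is symmetric and invariant under translations, $\Gamma$ is even and
\[
\Gamma''(0)=-E(\Lie_Th,\Lie_Th)\geq c'.
\]
The solution $\frac12(h_\tau+h_{-\tau})$ is odd under $\iota$. By Theorem \ref{thm:PW}, we can apply the Cauchy-Schwarz inequality to this solution and to $h$:
\[
\Gamma(\tau)^2\leq\tfrac12\,\Gamma(0)\big(\Gamma(0)+\Gamma(2\tau)\big).
\]
Since $\Gamma$ does not vanish identically, $\Gamma(0)>0$. The function $\tilde\Gamma:=\Gamma/\Gamma(0)$ satisfies
\[
\tilde\Gamma(2\tau)\geq2\tilde\Gamma(\tau)^2-1,\qquad\tilde\Gamma''(0)\geq c'/C',
\]
where we have used \eqref{eq:negative}. Fix $\sigma_1>0$ with $\sigma_1^2<c'/C'$. The inequality $\tilde\Gamma(\tau)\geq\cosh(\sigma_1\tau)$ holds for small $|\tau|$, and it passes from $\tau$ to $2\tau$. It therefore holds on $\R$.

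Finally, for every smooth $1$-form $\xi$,
\[
\Gamma(\tau)=-W(\Lie_Th,h_\tau)=-W\big(\Lie_Th,(h+\delta^*\xi)_\tau\big).
\]
Let $\mathcal{K}$ be the support of the Cauchy data of $\Lie_Th$. The right-hand side is bounded by a constant, independent of $\tau$ and $\xi$, times the supremum over $\{\tau\}\times\mathcal{K}$ of $h+\delta^*\xi$ and of its first derivatives. This proves the theorem.\qed

\appendix

\section{The black ring far from its horizon}\label{app:far}

We prove Lemma \ref{lem:far}. Let $\mathsf{h}:=\frac{\dd y^2}{y^2-1}+(y^2-1)\dd\psi^2$ be the metric of the hyperbolic plane, on which $-y$ is the hyperbolic cosine of the distance to the origin. Let $\varrho:=\nu(x-y)=\nu x+1/r$. Then $\varrho^{-2}(\mathsf{h}+\dd\Omega_2)$ is the Euclidean metric, in ring coordinates, on the complement of a circle of radius $1/\nu$ in $\R^4$ \cite{ER06}. We take $\eta:=-\dd t^2+\varrho^{-2}(\mathsf{h}+\dd\Omega_2)$.

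Say that a tensor on $\{r\geq4\}$ is $O(r^{-j})$ if it is bounded by a multiple of $r^{-j}$ together with each of its covariant derivatives, for the product metric $\mathsf{h}+\dd\Omega_2$ and uniformly in $\nu$. The function $y$, the Killing form $(y^2-1)\dd\psi$ and their covariant derivatives are bounded by multiples of $|y|$. As $\nu\leq\nu|y|=1/r$, it follows that $\nu$, $\nu x$, $\nu y$, $\varrho$ and $\nu(y^2-1)\dd\psi$ are $O(r^{-1})$, and that $(1+y)\dd\psi=(y-1)^{-1}(y^2-1)\dd\psi$ is $O(1)$. As in \eqref{eq:sphere},
\[
-\frac{G(y)}{\varkappa^2F(y)}\dd\psi^2-\frac{\dd y^2}{G(y)}=\frac1{1+\nu y}\Big(\mathsf{h}+\frac{\nu^2\big((y^2-1)\dd\psi\big)^2}{1+\nu^2+2\nu y}\Big).
\]
For $r\geq4$, $F(y)$ and the denominators on the right-hand side are at least $1/2$. Thus \eqref{eq:ring} gives
\[
g_\nu-\eta=S_0\,\dd t^2+2\varrho^{-1}S_1\,\dd t+\varrho^{-2}S_2,
\]
where $S_i$ is a covariant $i$-tensor which is $O(r^{-1})$.

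For a covariant $i$-tensor $S$, the Euclidean norm of $\varrho^{-i}S$ is the norm of $S$ for the product metric. By the formula for a conformal change of metric, its Euclidean derivative is $\varrho^{-i-1}(\varrho\nabla S+\dd\varrho*S)$, where $\nabla$ and the contractions $*$ refer to the product metric. If $S$ is $O(r^{-j})$, the tensor in parentheses is $O(r^{-j-1})$. The lemma follows by induction.\qed

\section{Data of negative energy on the black brane}\label{app:brane}

We prove Lemma \ref{lem:brane}. The negativity of the energy at long wavelengths was found in \cite{HW13}, and reductions to a single unknown similar to ours appear in \cite{HM06,Co21}. We need in addition data which are compactly supported and arise from a time derivative.

Write $\gamma=\dd\rho^2+r^2\dd\Omega_n+\dd z_1^2+\dd z_2^2$, where $(z_1,z_2)$ are Cartesian coordinates in the plane $(b,\phi)$. In this appendix $'$ denotes $\partial_\rho$. We have $r'=N=\sqrt f$ and $N'=\frac{n-1}2r^{-n}$. For $k>0$ set
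\[
A:=\frac{nN}r,\qquad V:=k^2+A'+\frac{A^2}n=k^2+\frac{n(n-1)}{2r^{n+1}},\qquad P:=(Nr^n)'=nr^{n-1}-\frac{n+1}2 .
\]
On the brane $\pi=0$ and $\beta=0$. If $\Pi=\Theta-(\tr\Theta)\gamma$ is divergence free and $u=(0,\sqrt\gamma\,\Pi)$, then
\[
\mathbf{A}u=(2N\Theta,0),\qquad\mathfrak{H}''(\mathbf{A}u,\mathbf{A}u)=2\,\mathcal{U}(2N\Theta).
\]
Here $\mathcal{U}(q)$ is the coefficient of $\epsilon^2$ in $-\int N\,\mathrm{Scal}_{\gamma_\epsilon}\mathrm{dvol}_{\gamma_\epsilon}$, for any compactly supported variation $\gamma_\epsilon=\gamma+\epsilon q+O(\epsilon^2)$. It depends only on $q$ because $\gamma$ is a critical point. By gauge invariance, $\mathcal{U}(2N\Theta)$ does not change if we add to $2N\Theta$ the Lie derivative of $\gamma$ along a compactly supported vector field. The same holds per period for data which are periodic in the plane.

\paragraph{Solutions of the constraint.} Let $w(r)$ be real, smooth and compactly supported in $]1,+\infty[$, and define
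\[
\alpha:=\frac{w'}{r^nV},\qquad e_0:=\frac{n\alpha}{k^2r},\qquad e_2:=\frac{Ae_0}n-\frac w{k^2r^{n+1}},\qquad e_1:=e_0'+Ae_0-ne_2 .
\]
Since $ne_2'+(n+1)Ae_2=r^{-n-1}(r^{n+1}ne_2)'$, we find
\begin{equation}\label{eq:constraint}
A(e_1-e_2)-ne_2'=-\Big(A'+\frac{A^2}n\Big)e_0+\frac{nw'}{k^2r^{n+1}}=k^2e_0 .
\end{equation}
For a function $Y(z_1,z_2)$, put $\Delta Y:=\partial_{z_1}^2Y+\partial_{z_2}^2Y$ and
\begin{align*}
\Theta_Y&:=Y\big(e_1\dd\rho^2+e_2r^2\dd\Omega_n\big)+2e_0\,\dd\rho\,\dd Y,\\
\Pi_Y&:=\Theta_Y-(\tr\Theta_Y)\gamma+A^{-1}e_0\,(\Delta Y+k^2Y)\,r^2\dd\Omega_n .
\end{align*}
The components of $\dv\Pi_Y$ along the plane are $(e_0'+Ae_0-e_1-ne_2)\dd Y=0$. Its $\rho$ component is $\big(A(e_1-e_2)-ne_2'-k^2e_0\big)Y$, which vanishes by \eqref{eq:constraint}. So $\Pi_Y$ is divergence free for every $Y$.

\paragraph{The energy of a plane wave.} Let $Y=\cos(kz)$ with $z:=z_1$, so that $\Theta=\Theta_Y$. We add to $2N\Theta_Y$ the Lie derivative of $\gamma$ along $-re_2Y\partial_\rho$. The spherical component cancels, and $Ne_1-(re_2)'=\alpha$ by \eqref{eq:constraint}. The result is
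\[
2\alpha Y\dd\rho^2+2\vartheta\,\dd\rho\,\dd Y,\qquad\vartheta:=2Ne_0-re_2=k^{-2}\big(r^{-n}w+A\alpha\big).
\]
This is the first variation of $\gamma_\epsilon:=\mathsf{m}+r^2\dd\Omega_n+\dd z_2^2$, where
\[
\mathsf{m}:=Q^2\dd\rho^2+(\dd z+j\,\dd\rho)^2,\qquad Q:=\ee^{\epsilon\alpha Y},\qquad j:=\epsilon\vartheta\,\partial_zY .
\]
The scalar curvature of this warped product is
\[
\mathrm{Scal}_{\mathsf{m}}-\frac{2n}r\dv_{\mathsf{m}}\nabla r+\frac{n(n-1)}{r^2}\Big(1-\frac f{Q^2}\Big).
\]
Up to derivatives with respect to $z$, we have $Q\,\mathrm{Scal}_{\mathsf{m}}=2(Q^{-1}\partial_zj)'$ and $Q\dv_{\mathsf{m}}\nabla r=(N/Q)'$. We multiply by $NQr^n$, integrate over a period in $z$, and integrate by parts in $\rho$ over a bounded interval containing the supports. Using $P'=n(n-1)Nr^{n-2}$ and $2nN(Nr^{n-1})'=(1+f)P'$, we obtain
\[
\iint\Big(-2P\,\frac{\partial_zj}Q+P'\big(Q+Q^{-1}\big)\Big)\dd\rho\,\dd z
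\]
up to a constant independent of $\epsilon$. The coefficient of $\epsilon^2$ is $\iint(P'\alpha^2-2Pk^2\vartheta\alpha)Y^2\,\dd\rho\,\dd z$. As $2PA-P'=n(n+1)Nfr^{n-2}$, the energy per period is a positive multiple of
\begin{equation}\label{eq:Uk}
U_k(w):=\int_1^\infty\Big(\frac{2P\,w\,\partial_rw}{r^{2n}V}+\frac{n(n+1)f^2(\partial_rw)^2}{r^{n+2}V^2}\Big)\dd r .
\end{equation}

\paragraph{Choice of $w$ and $k$.} Formula \eqref{eq:Uk} makes sense, and is continuous in $k\geq0$, for Lipschitz functions $w$ which vanish near $r=1$ and are constant for large $r$. Taking $f\in\left]0,1\right[$ as the variable, we get
\[
\frac{n(n-1)}2U_0(w)=\int_0^1\Big(\big(n-1+(n+1)f\big)w\,\partial_fw+2(n+1)f^2(\partial_fw)^2\Big)\dd f .
\]
Fix $\frac{n-1}{n+1}<f_1<1$. Let $w=f^{-1/2}v$ for $f\leq f_1$, where $v$ vanishes near $0$ and $v(f_1)=1$, and let $w=f_1^{-1/2}$ for $f\geq f_1$. An integration by parts gives
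\[
\frac{n(n-1)}2U_0(w)=\frac{n-1}{2f_1}-\frac{n+1}2+2(n+1)\int_0^{f_1}f(\partial_fv)^2\,\dd f .
\]
If $v$ vanishes on $[0,\delta]$ and is affine in $\ln f$ on $[\delta,f_1]$, the last integral equals $1/\ln(f_1/\delta)$. So $U_0(w)<0$ for small $\delta$. This remains true after smoothing $w$, and we can then fix $k>0$ such that $U_k(w)<0$.

We finally replace $w$ by $\chi(r/R)w$. Since $V\geq k^2$, this changes \eqref{eq:Uk} by $O(R^{-n-1})$. For large $R$ we obtain a compactly supported $w$ with $U_k(w)<0$.

\paragraph{Localization in the plane.} With $w$ and $k$ now fixed, the map $Y\mapsto\Pi_Y$ is a differential operator which commutes with the Euclidean motions of the plane. By Plancherel's theorem, there is a real polynomial $\mathsf{q}$ such that, for real $Y\in\mathcal{C}^\infty_{\mathrm{c}}(\R^2)$ and $u=(0,\sqrt\gamma\,\Pi_Y)$,
\[
\mathfrak{H}''(\mathbf{A}u,\mathbf{A}u)=\langle Y,\mathsf{q}(-\Delta)Y\rangle_{L^2(\R^2)}.
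\]
The number $\mathsf{q}(k^2)$ is a positive multiple of the energy per period of the plane wave, so it is negative. Let $\chi_0\in\mathcal{C}^\infty_{\mathrm{c}}(]1,2[)$ be real and nonzero, and let $Y:=\chi_0(b/R)\cos(kb)$. As $R\to\infty$, we have $\|(\Delta+k^2)^iY\|_{L^2}=o(\|Y\|_{L^2})$ for every $i\geq1$, whence
\[
\langle Y,\mathsf{q}(-\Delta)Y\rangle_{L^2}=\big(\mathsf{q}(k^2)+o(1)\big)\|Y\|_{L^2}^2<0
\]
for large $R$. Since $Y$ is radial and vanishes near $b=0$, the tensor $\Pi_Y$ is polar and compactly supported in $\{r>1,\,b>0\}$. This proves Lemma \ref{lem:brane}.\qed

\end{document}
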